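\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sgn}{\operatorname{Sgn}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{Defi}{Definition}

\title{Stability of reflected Brownian motion is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reflected Brownian motion in the orthant is specified by a drift, a covariance matrix and a reflection matrix. General criteria for its positive recurrence, and for the attraction of all its fluid paths to the origin, are known only up to dimension three. Gamarnik and Katz proved that attraction from a prescribed starting state is undecidable, and conjectured the same for these two properties.

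We prove both conjectures. They hold in a fixed dimension, for one fixed reflection matrix and every nonsingular covariance matrix. The only input is the drift, which ranges over a line. No algorithm can even distinguish the drifts for which all fluid paths are attracted to the origin from those for which the process tends to infinity almost surely.
\end{abstract}

\section{Introduction}

A Semimartingale Reflected Brownian Motion (SRBM) moves like a Brownian motion inside the orthant $\R^d_+$ and is pushed in a fixed direction on each face. These directions are the columns of the reflection matrix $R$. Such processes describe queueing networks in heavy traffic, and a steady state analysis of them begins with the question of positive recurrence.

The main tool for this question is the fluid model, obtained by deleting the noise. Dupuis and Williams~\cite{DW} showed that an SRBM is positive recurrent if its fluid model is \emph{globally stable}, meaning that all fluid paths are attracted to the origin. For $d\le3$ the two properties are equivalent and have an explicit description, due to El Kharroubi, Ben Tahar and Yaacoubi~\cite{EBY00,EBY02} and to Bramson, Dai and Harrison~\cite{BDH}. Bramson~\cite{Bramson} showed that the equivalence fails for $d=6$. No general description of either property is known for $d\ge4$.

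Following undecidability results for constrained random walks and queueing networks \cite{Gamarnik,GK09}, Gamarnik and Katz~\cite{GK10} proved that no algorithm decides whether the fluid paths from a \emph{given} starting state are attracted to the origin. The journal version~\cite{GK15} obtains this in every sufficiently large fixed dimension. They conjectured that global stability and positive recurrence are undecidable too, and named an obstacle to each. Global stability involves starting states which encode no computation. Positive recurrence requires a computation to survive the noise forever.

In this paper we prove both conjectures. Moreover, a single matrix $R$ suffices, and only one parameter of the drift is varied. The same family of examples gives the result of~\cite{GK10,GK15} for every choice of the starting state. We also show that global stability is recursively enumerable, so it is exactly as hard as the Halting Problem.

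The proof is a reduction from Counter Machines, and it borrows several ideas. We handle arbitrary starting states by the recursion of Hooper~\cite{Hooper}, in a form close to that of Cassaigne, Ollinger and Torres-Avil\'es~\cite{COT}, and we undo computations as Bennett does~\cite{Bennett}. Hooper's theorem was applied to global stability in discrete time by Blondel, Bournez, Koiran and Tsitsiklis~\cite{BBKT}. Stacks are stored in real numbers as in Moore~\cite{Moore}, and a map is iterated by two alternating registers as in Branicky~\cite{Branicky}. We handle the noise by computing along an expanding spiral; escape of an SRBM along a spiral goes back to~\cite{EBY00}.

The closest work on another model is that of Baeumer and Kresin~\cite{BK}, who prove that stationarity of Hawkes processes with inhibition is undecidable, in a dimension that grows with the program. Their overall plan is the same as ours: a Hooper machine, geometric growth which outruns the noise, and extra coordinates which end the growth when the computation fails. Global stability of homogeneous polynomial vector fields was also recently shown to be undecidable~\cite{SLL}. These results concern continuous vector fields, whereas a fluid path changes its velocity only on the boundary and need not be unique. The new ingredients here are a simulation by reflections alone, a switch which brings every fluid path to the origin, and a way of passing the input through the drift.

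Section~\ref{sec:results} contains the definitions and the main result. Section~\ref{sec:machines} turns a Counter Machine into a piecewise affine map. Section~\ref{sec:reduction} builds a network of relays which iterates this map, and Section~\ref{sec:dynamics} analyzes it. Section~\ref{sec:switch} modifies the network so that halting makes it stable. Section~\ref{sec:wrapup} realizes the result as a Skorokhod problem and completes the proofs.

We use the following notation. $|\cdot|$ is the maximum norm, $\one$ is a vector of ones, and $x^\pm=\max(\pm x,0)$ coordinatewise. $\Sgn(x)$ is $\{1\}$ for $x>0$, $\{-1\}$ for $x<0$, and $[-1,1]$ for $x=0$. When an interval $[s,t]$ is understood, $\Delta t=t-s$ and $\Delta f=f(t)-f(s)$.

\section{Skorokhod problem, stability and the main result}\label{sec:results}

Let $R\in\R^{d\times d}$, $\theta\in\R^d$, $z_0\in\R^d_+$, and let $w$ be a continuous path with $w(0)=0$. A solution of the Skorokhod problem is a pair of continuous paths $(y,z)$ with
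\begin{equation}\label{eq:SP}
z(t)=z_0+\theta t+w(t)+Ry(t)\in\R^d_+,\qquad y(0)=0,
\end{equation}
such that each $y_i$ is nondecreasing and is constant on every interval where $z_i>0$. The matrix $R$ is \emph{completely-$\mathcal S$} if each principal submatrix $\tilde R$ satisfies $\tilde Ru>0$ for some $u\ge0$. For such $R$ a solution always exists. Moreover, on any interval the oscillation of $y$ is at most a constant, depending only on $R$, times that of $\theta t+w(t)$~\cite{BE}. We call this the oscillation inequality.

Solutions with $w=0$ are \emph{fluid paths}. They are uniformly Lipschitz. They are preserved by the scaling $z(\lambda t)/\lambda$, by concatenation and by locally uniform limits. An SRBM $Z$ with data $(\theta,\Sigma,R)$ is an adapted solution in which $w$ is a driftless Brownian motion with nonsingular covariance matrix $\Sigma$. For completely-$\mathcal S$ matrices it exists, is unique in law and is a strong Markov process~\cite{TW}.

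\begin{Defi}
The fluid model $(z_0,\theta,R)$ is stable if $z(t)\to0$ for every fluid path from $z_0$. The pair $(\theta,R)$ is globally stable if this holds for all $z_0$. An SRBM is positive recurrent if, from every state, it hits every neighborhood of the origin in finite expected time. It is transient if, from every state, $|Z(t)|\to\infty$ almost surely.
\end{Defi}

By the Markov property, a transient SRBM is not positive recurrent and has no stationary distribution.

\begin{theorem}[\cite{DW}]\label{thm:DW}
If $R$ is completely-$\mathcal S$ and $(\theta,R)$ is globally stable, then the SRBM $(\theta,\Sigma,R)$ is positive recurrent for every nonsingular $\Sigma$.
\end{theorem}

Three decision problems are listed in~\cite{GK10}:
\begin{enumerate}
\item[\textbf{(a)}] positive recurrence of the SRBM $(\theta,\Sigma,R)$;
\item[\textbf{(b)}] global stability of $(\theta,R)$;
\item[\textbf{(c)}] stability of $(z_0,\theta,R)$.
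\end{enumerate}
Problem (c) is the one treated in~\cite{GK10,GK15}. Our main result covers all three.

\begin{theorem}\label{thm:main}
Let $\HH$ be a recursively enumerable set of positive integers. There exist $d$, a completely-$\mathcal S$ matrix $R\in\Q^{d\times d}$ and vectors $\theta^0,\theta^1\in\Q^d$ such that the following holds for every $n\ge1$, with $\theta=\theta^0+4^{-n}\theta^1$, and for every nonsingular covariance matrix $\Sigma$.
\begin{enumerate}
\item[(i)] If $n\in\HH$, then $(\theta,R)$ is globally stable and the SRBM $(\theta,\Sigma,R)$ is positive recurrent.
\item[(ii)] If $n\notin\HH$, then from every $z_0$ there is a fluid path tending to infinity, and the SRBM $(\theta,\Sigma,R)$ is transient.
\end{enumerate}
\end{theorem}

\begin{coro}\label{cor:main}
There is $d_0$ such that for every $d\ge d_0$ there is a completely-$\mathcal S$ matrix $R\in\Q^{d\times d}$ with the following property. For any fixed $z_0$ and nonsingular $\Sigma$, each of the problems (a), (b), (c), with input $\theta\in\Q^d$, is undecidable. Problem (b) is many-one complete among recursively enumerable sets.
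\end{coro}

In particular, unlike in dimension three, the set of stable drifts need not be described by finitely many polynomial inequalities: a line can enter and leave it infinitely often.

Our $d_0$ is large and we have not computed it. The dimensions $4\le d<d_0$ remain open, as does the case where all principal minors of $R$ are positive. We also do not determine whether positive recurrence is recursively enumerable.

\section{Counter Machines and halting from every configuration}\label{sec:machines}

A Counter Machine has a finite control and finitely many counters, which it can increment, decrement and test for zero. We fix $\HH$ and use the following classical fact~\cite{Minsky}: there is a Counter Machine $\mathcal C$ which, started with $n$ in its first counter and zero in the others, halts if and only if $n\in\HH$. We shall convert $\mathcal C$ into a machine with real registers, which receives $n$ through a parameter $\rho=4^{-n}$.

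\begin{Defi}
An affine machine with $\nu$ registers is a finite list of rules. Rule $j$ consists of a map $g_j(x)=A_jx+b_j+\rho b_j'$, with rational coefficients and $A_j$ invertible, and a set $X_j=\{x:\psi_j(x)\ge0\}$. Here $\psi_j$ is the minimum of finitely many rational affine functions of $(x,\rho)$, each nonconstant in $x$. For every $\rho\in[0,1]$ the sets $X_j$ are disjoint, and $X_j,\,g_j(X_j)\subset[0,1]^\nu$. The machine moves from $x\in X_j$ to $g_j(x)$, and stops if $x$ lies in no $X_j$.
\end{Defi}

We describe affine machines by programs. To the symbols $s$ of a finite alphabet assign increasing rational affine maps $\phi_s$ sending $[0,1]$ onto disjoint subintervals of $[0,1]$. A register with value in $\phi_s([0,1])$ has \emph{top symbol} $s$; a register may have no top symbol. To push $s$ is to apply $\phi_s$, and to pop it is to apply $\phi_s^{-1}$. A register used in this way is a \emph{stack}. Its \emph{height} is the number, possibly infinite, of symbols $1$ that can be popped in succession.

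A counter is stored as the height of a stack, and the current location in the program is the top symbol of one more stack. Each branch of each instruction is then a rule. The machine stops if a required top symbol is missing, if a test has no applicable branch, or if an instruction would leave the unit cube.

\begin{lemma}\label{lem:inner}
There are an affine machine $\II$ and an invertible rational affine map $\iota$, sending the unit cube into itself, with the following property for $\rho=4^{-n}$. The runs of $\II$ from all points in the image of the cube under $\iota$ use the same sequence of rules, and this sequence is finite if and only if $n\in\HH$.
\end{lemma}

\begin{proof}
The map $\iota$ pushes the initial location, pushes a symbol $\#\ne1$ on every counter, and leaves one further register $\omega$ unchanged. The program performs rounds $j=1,2,\ldots$, using counters for its loops. In round $j$ it divides $\omega$ by $4$, $j+1$ times, and adds $\rho$ to it. It then makes the following test for $i=1,\ldots,j$: if $\omega\le1/8$, multiply $\omega$ by $4$; if $\omega\ge1/4$, abandon the rounds and run $\mathcal C$ on input $i$.

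Suppose a round starts with $\omega=\omega_0\in[0,1]$. At its $i$-th test,
\[
\omega=4^{i-1-n}+4^{i-j-2}\omega_0 .
\]
This is at most $1/8$ if $i<n$, and lies in $[1/4,5/16]$ if $i=n$. So, whatever the initial contents of the registers, round $n$ starts $\mathcal C$ on input $n$.
\end{proof}

Thus applying $\iota$ starts a fresh computation without destroying the old contents. We use this to start fresh computations inside one another.

\begin{prop}\label{prop:mortal}
There is an affine machine with the following properties for $\rho=4^{-n}$. If $n\in\HH$, it stops from every starting point. If $n\notin\HH$, there is a ball all of whose points run forever, using the same sequence of rules.
\end{prop}

\begin{proof}
Add to the registers of $\II$ a history stack, two stacks $A,B$ and a new location stack. A \emph{forward step} applies a rule of $\II$ and pushes its name on the history stack. A \emph{backward step} pops a name $j$ and applies $g_j^{-1}$, provided the result is in $X_j$. The machine stops if such a step is impossible. It runs the following procedure $P(A,B,s)$, where $s\in\{\mathsf u,\mathsf d,\mathsf t\}$ is a return symbol.
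\begin{enumerate}
\item Push $s$ on $B$ and apply $\iota$ to the registers of $\II$.
\item While the top of $A$ is $1$: call $P(B,A,\mathsf u)$; move a $1$ from $A$ to $B$; make a forward step.
\item While the top of $B$ is $1$: move a $1$ from $B$ to $A$; make a backward step; call $P(B,A,\mathsf d)$.
\item Apply $\iota^{-1}$ and pop a return symbol from $B$. If it is $\mathsf t$, push $1$ on $A$ and call $P(A,B,\mathsf t)$. Otherwise exchange the names $A$ and $B$, stop unless the top of the new $A$ is $1$, and resume after the call in line 2 (for $\mathsf u$) or in line 3 (for $\mathsf d$).
\end{enumerate}
A call is a jump to line 1, and the location records which stack is currently named $A$. So the control is finite. The \emph{size} of a call is the height of its first argument when the call is made.

Suppose that the sequence in Lemma~\ref{lem:inner} has at least $k$ rules, and consider a call of size $k$. If no symbol lies under the $k$ ones, the machine stops. Otherwise we claim that the call reaches line 4 and pops its own return symbol, with all registers other than the location restored. This follows by induction on $k$. Line 2 makes calls of sizes $0,\ldots,k-1$, which restore the registers, and between them it makes $k$ steps of $\II$. Line 3 undoes these steps, making calls of sizes $k-1,\ldots,0$. The test in line 4 succeeds after each of these inner calls.

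If $n\notin\HH$, start at line 1 of $P(A,B,\mathsf t)$ with $\#$ on top of $A$ and all else arbitrary. The machine makes calls of sizes $0,1,2,\ldots$ forever. Its sequence of rules does not depend on the starting point, and the set of these starting points contains a ball.

Now let $n\in\HH$, let the sequence in Lemma~\ref{lem:inner} have $N$ rules, and suppose that some run is infinite. A call of size greater than $N$, possibly infinite, stops the machine when it attempts its $(N+1)$-st forward step. So every call made during the run has size at most $N$ and is completed. The symbol $\mathsf t$ is never popped, since that would lead to calls of unbounded size.

Delete the completed calls from the run. What remains is infinite. Every loop in it ends, because the sizes of its successive calls are strictly monotone and lie in $[0,N]$. So it contains infinitely many executions of line 4. Let $h_j$ be the height of $A$ at the $j$-th of them. After that execution $B$ has height $h_j$ and $A$ has height at least $1$. Moves preserve the sum of the two heights, and $B$ has height $0$ at the next execution of line 4. Hence $h_{j+1}\ge h_j+1$. But if $h_j\ge1$, then in the meantime line 3 makes a call of size at least $h_j-1$. So $h_j\le N+1$ for all $j$, a contradiction.
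\end{proof}

From now on $\nu$, $g_j$ and $\psi_j$ refer to this machine. Define $\psi:\R^\nu\to\R$ and $F:\R^\nu\to[0,1]^\nu$ by
\begin{equation}\label{eq:F}
\psi=\max_j\psi_j,\qquad
F_i=\max\Big\{0,\ \max_j\min\big\{1,\ g_{j,i}+J\min(\psi_j,0)\big\}\Big\}.
\end{equation}
The sets $\{(x,\rho):x\in X_j,\ 0\le\rho\le1\}$ are compact and disjoint. So we can fix an integer $J$ such that $F=g_j$ on $X_j$ for all $j$ and all $\rho\in[0,1]$. Fix also an integer $Q\ge2$ bounding the operator norms of all $A_j^{-1}$.

\begin{lemma}\label{lem:F}
Let $\rho=4^{-n}$. If $n\in\HH$, no infinite orbit of $F$ stays in $\{\psi\ge0\}$. If $n\notin\HH$, there are $x^*\in[0,1]^\nu$ and $\delta>0$ such that every sequence with $x_0=x^*$ and $|x_{k+1}-F(x_k)|\le\delta Q^{-2k}$ for all $k$ satisfies $\psi(x_k)\ge\delta Q^{-k}$ for all $k$.
\end{lemma}

\begin{proof}
The first statement restates Proposition~\ref{prop:mortal}. For the second, let the ball in that proposition have center $x^*$ and radius $\delta_0$. Let $G_k$ be the composition of the first $k$ maps that it uses, and put $\tilde x_k=G_k^{-1}(x_k)$. If $\tilde x_k$ is in the ball, then $F(x_k)=G_{k+1}(\tilde x_k)$, so $|\tilde x_{k+1}-\tilde x_k|\le\delta Q^{1-k}$. For $\delta\le\delta_0/(4Q)$, induction gives $|\tilde x_k-x^*|\le\delta_0/2$ for all $k$. Therefore the ball of radius $\delta_0Q^{-k}/2$ about $x_k$ lies in one set $X_j$. Each affine function defining $\psi_j$ is nonconstant in $x$, so $\psi_j(x_k)\ge\delta Q^{-k}$ when $\delta$ is small enough.
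\end{proof}

\section{A reduction of the machine into a relay network}\label{sec:reduction}

We first outline the rest of the proof. A relay is a device whose output moves at speed $\pm1$ according to the sign of its input. We build a network of relays which computes the $k$-th iterate of $F$ at a time of order $\Lambda^k$, and stores it in units of that time. In these units the Brownian fluctuations decay geometrically, as Lemma~\ref{lem:F} requires. The network has an output $a$ which can stay nonnegative only while the machine runs. We then add a switch which trips when $a$ falls and drives every coordinate to zero. Finally, each relay is realized by two coordinates of a Skorokhod problem.

One definition covers both exact and noisy relays. Let $\eta\ge0$ be a nondecreasing function of time. A continuous scalar path $v$ is an \emph{$\eta$-response} to a continuous input $f$ if, on every interval $[s,t]$,
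\begin{align}
&|\Delta v|\le\Delta t+\eta(t),\label{eq:R1}\\
&|\Delta v\mp\Delta t|\le\eta(t)\quad\text{whenever }\pm f>\eta(t)\text{ throughout }(s,t).\label{eq:R2}
\end{align}
For $\eta=0$ this says that $v$ is Lipschitz and $\dot v\in\Sgn(f)$ almost everywhere.

A \emph{signal} is a linear form $f(v,t)$ in $v_1,\ldots,v_m$, $t$ and $\rho t$, with rational coefficients. We write $\|f\|$ for the sum of their absolute values. A \emph{network} is a list of signals $L_1,\ldots,L_m$. An \emph{$\eta$-solution} is a path $v$ in $\R^m$ such that each $v_i$ is an $\eta$-response to $L_i(v(t),t)$; it is \emph{exact} if $\eta=0$. Along an $\eta$-solution, every signal satisfies $|\Delta f|\le\|f\|(\Delta t+\eta(t))$.

We write $O(\eta)$ for a quantity bounded by $\eta(t)$ times a constant depending only on the network. We often use the following \emph{last exit argument}. Suppose that $g$ is continuous, $g(s_0)\le\epsilon$, and $g(t)-g(s)\le\epsilon'$ whenever $g>\epsilon$ on $(s,t)$. Then $g(t)\le\epsilon+\epsilon'$, as one sees by taking for $s$ the last time in $[s_0,t]$ with $g(s)\le\epsilon$.

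\begin{lemma}\label{lem:gate}
Given signals $f_1,f_2$, let $E=\|f_1\|+\|f_2\|+1$. Add two relays $v',v''$ with inputs $f_1-g$ and $f_2-g$, where $g=E(v'+v''+t)$. If $g=\max(f_1,f_2)$ at the initial time of an $\eta$-solution, then $g=\max(f_1,f_2)+O(\eta)$ at all later times.
\end{lemma}

\begin{proof}
Suppose $f_1-g>\eta(t)$ on $(s,t)$. By (\ref{eq:R2}) for $v'$ and (\ref{eq:R1}) for $v''$, we have $\Delta g\ge E\Delta t-2E\eta(t)$. Hence $\Delta(f_1-g)\le3E\eta(t)$. The same holds for $f_2$. If $g-\max(f_1,f_2)>\eta(t)$ on $(s,t)$, then $\Delta g\le-E\Delta t+2E\eta(t)$, so this difference increases by at most $3E\eta(t)$. Apply the last exit argument to the three differences.
\end{proof}

We call such a pair of relays a \emph{gate}. By adding gates one after another, any expression formed from signals by rational linear combinations, maxima and minima is \emph{computed} by a signal, up to an error $O(\eta)$. This applies to
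\[
\hat F(r,t)=tF(r/t)\in[0,t]^\nu,\qquad \hat\psi(r,t)=t\psi(r/t),
\]
which are given by (\ref{eq:F}) with the constants $1$ and $\rho$ replaced by $t$ and $\rho t$. Both functions are Lipschitz, uniformly in $\rho\in[0,1]$. Let the integer $D\ge1$ be a Lipschitz constant of $\hat F$ in $t$, and let $\Lambda=2Q^6$. The network has three parts, together with the gates they need.

\medskip\noindent\emph{The clock.} Two relays $v_1,v_2$ have the respective inputs
\begin{equation}\label{eq:clock}
c^0=\tfrac{\Lambda-1}2v_1-\tfrac{\Lambda+1}2v_2,\qquad
c^1=\tfrac{\Lambda+1}2v_1+\tfrac{\Lambda-1}2v_2 .
\end{equation}

\noindent\emph{The registers.} There are two vectors of signals $r^0,r^1\in\R^\nu$. Each coordinate has the form $r^j_i=D(v'+v'')$, with two relays of its own. The \emph{walls} of $r^j$ are
\begin{equation}\label{eq:walls}
\ell^j_\pm=\hat F(\Lambda r^{1-j},t)\pm D|c^j|\one .
\end{equation}
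The inputs of the two relays of $r_i^j$ are signals computing $\ell^j_{+,i}-r^j_i$ and $\ell^j_{-,i}-r^j_i$. So a register rests between its walls and is pushed when one of them reaches it.

\medskip\noindent\emph{The output.} Choose an integer $D'$ such that $|\Delta\hat\psi(r^j,t)|\le(D'-1)(\Delta t+\eta(t))$ along all $\eta$-solutions. The signal $a$ computes
\begin{equation}\label{eq:a}
\min\Big\{|c^0|+|c^1|-t,\ \ \hat\psi(r^0,t)+D'|c^0|,\ \ \hat\psi(r^1,t)+D'|c^1|\Big\}.
\end{equation}

This completes the network. Its coefficients do not depend on $\rho$.

\section{Dynamics of the relay network}\label{sec:dynamics}

The next theorem is the main technical step.

\begin{theorem}\label{thm:network}
Let $\rho=4^{-n}$.
\begin{enumerate}
\item[(i)] If $n\in\HH$, no exact solution on $[0,\infty)$ with $v(0)=0$ has $a\ge0$ at all times.
\item[(ii)] If $n\notin\HH$, there is $v^*\in\R^m$ with the following property. For every $C_0$ and all sufficiently large $T$, each $\eta$-solution on an interval $[T,T']$, with $\eta(t)=C_0t^{2/3}$ and $v(T)=Tv^*$, has $a\ge t^{3/4}$ on that interval.
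\end{enumerate}
\end{theorem}

We prove both parts together. In the \emph{exact case} we assume that a solution as in (i) exists and seek a contradiction. In the \emph{noisy case} we take a solution as in (ii), where $v^*$ is chosen so that at $(v,t)=(v^*,1)$
\begin{equation}\label{eq:init}
(c^0,c^1)=(\Lambda-1,0),\qquad r^0=x^*/\Lambda,\qquad r^1=F(x^*),
\end{equation}
and every gate has its correct value. This is possible because each of these signals has its own relays. We may assume $T'=\infty$. Indeed, the inclusion $\dot v_i\in\Sgn(L_i)$ is bounded and upper semicontinuous with compact convex values, so it has a solution from every state~\cite{Filippov}. Continuing an $\eta$-solution by an exact one preserves (\ref{eq:R1}) and (\ref{eq:R2}).

Lemma~\ref{lem:gate} applies in both cases. Superscripts of $c$ and $r$ are read modulo $2$. Values of $\eta$ at times within a bounded ratio of each other are comparable, and we do not distinguish them inside $O(\cdot)$.

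\subsection{Dynamics of the clock}

\begin{lemma}\label{lem:clock}
There are times $0<t_1<t_2<\cdots$, with $t_1=T$ in the noisy case, such that $t_{k+1}=\Lambda t_k+O(\eta)$, $t_{k+1}\ge\Lambda t_k/2$, and for $t\in[t_k,t_{k+1}]$
\begin{equation}\label{eq:c}
|c^k|=\Lambda(t-t_k)+O(\eta),\qquad |c^{k+1}|=t_{k+1}-t+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
In the exact case, $a\ge0$ gives $(c^0,c^1)\ne0$ for $t>0$. If one clock coordinate is nonzero, then by (\ref{eq:clock}) the other moves at speed at least $1$, in a direction determined by the sign of the first. So the path crosses the axes transversally and circles the origin. Off the axes $|c^0|+|c^1|$ has derivative $\Lambda-1$, so it equals $(\Lambda-1)t$. Let $t_1>0$ be a time with $c^1=0$. In both cases we now have $c^1(t_1)=0$ and $|c^0(t_1)|=(\Lambda-1)t_1$.

Put $\sigma_k=|c^{k+1}(t_k)|$ and $\bar\eta=\eta(2\Lambda t_k)$. Assume inductively that $|c^k(t_k)|\le\bar\eta$ and $|\sigma_k-(\Lambda-1)t_k|\le t_k$. The clock is invariant under rotation by a right angle, so we may suppose that $k$ is odd and $c^0(t_k)=\sigma_k$. Let $t_{k+1}$ be the first time after $t_k$ with $c^0\le\bar\eta$, or $2\Lambda t_k$ if that is earlier.

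On $[t_k,t_{k+1}]$ the output $v_1$ increases at unit rate, up to $O(\eta)$. By (\ref{eq:R1}) for $v_2$, we get $c^1\ge t-t_k-O(\eta)$. So $c^1>\bar\eta$ outside an initial interval of length $O(\eta)$, and $v_2$ also increases at unit rate, up to $O(\eta)$. Hence
\[
c^0=\sigma_k-(t-t_k)+O(\eta),\qquad c^1=\Lambda(t-t_k)+O(\eta).
\]
If $\eta=0$ or $T$ is large, it follows that $t_{k+1}<2\Lambda t_k$ and
\[
t_{k+1}=t_k+\sigma_k+O(\eta)\ge\Lambda t_k/2,\qquad \sigma_{k+1}=\Lambda\sigma_k+O(\eta).
\]
Thus $\sigma_k-(\Lambda-1)t_k$ changes by $O(\eta(t_k))$ in step $k$. It starts at zero, and the $t_k$ grow geometrically, so it is $O(\eta(t_k))$ uniformly in $k$. This closes the induction and proves the lemma.
\end{proof}

\subsection{Dynamics of the registers}

\begin{lemma}\label{lem:reg}
Let $x_k=r^k(t_k)/t_k$. Then $x_{k+1}=F(x_k)+O(\eta(t_k)/t_k)$ for $k\ge2$, and in the noisy case also for $k=1$.
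\end{lemma}

\begin{proof}
We begin with a comparison principle. Let $r$ be one coordinate of a register, with walls $\ell_-\le\ell_+$. Let $\lambda$ be a continuous function on an interval, with $r\le\lambda+O(\eta)$ at the left end. Then $r\le\lambda+O(\eta)$ on the whole interval, provided that either
\begin{enumerate}
\item[(A)] $\lambda$ is nondecreasing and $\ell_-\le\lambda+O(\eta)$, or
\item[(B)] $\lambda$ is $2D$-Lipschitz and $\ell_+\le\lambda+O(\eta)$.
\end{enumerate}
Indeed, suppose that $r-\lambda$ exceeds a large multiple of $\eta(t)$ on $(s,t)$. In case (A) one relay of $r$ has input below $-\eta(t)$, so $\Delta r\le O(\eta)$. In case (B) both do, so $\Delta r\le-2D\Delta t+O(\eta)$. In either case $\Delta(r-\lambda)\le O(\eta)$, and the last exit argument applies. The mirror images of (A) and (B) give lower bounds.

Since $\ell_-\le t$ and $\ell_+\ge0$, (A) shows that at all times
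\begin{equation}\label{eq:range}
-O(\eta)\le r\le t+O(\eta).
\end{equation}

Let $I_1=[t_1,2t_1]$ and $I_k=[2t_{k-1},2t_k]$ for $k\ge2$. By (\ref{eq:c}), $|c^{k-1}|\ge t-O(\eta)$ on $I_k$. So on $I_k$ the walls of $r^{k-1}$ satisfy $\ell_-\le O(\eta)$ and $\ell_+\ge t-O(\eta)$. By (\ref{eq:range}) and (A), $r^{k-1}$ stays within $O(\eta)$ of its value $\bar r$ at the left end of $I_k$. The walls of $r^k$ on $I_k$ are therefore
\[
\Phi_k(t)\pm D|c^k|\one+O(\eta),\qquad\text{where }\Phi_k(t)=\hat F(\Lambda\bar r,t)\text{ is $D$-Lipschitz}.
\]

Let $k\ge2$. The left end of $I_k$ belongs to $I_{k-1}$, so at that time $r^k$ lies between its walls, up to $O(\eta)$. On $[2t_{k-1},t_k]$ we have $|c^k|=t_k-t+O(\eta)$. Applying (B) and its mirror image to the coordinates of $\Phi_k(t)\pm D(t_k-t)\one$ gives
\begin{equation}\label{eq:sample}
r^k(t_k)=\Phi_k(t_k)+O(\eta).
\end{equation}
In the noisy case (\ref{eq:sample}) also holds for $k=1$, by (\ref{eq:init}).

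On $[t_k,2t_k]$ we have $|c^k|\ge t-t_k-O(\eta)$. So the constant $\Phi_k(t_k)$ lies between the walls, up to $O(\eta)$, and (A) gives $r^k(2t_k)=t_kx_k+O(\eta)$. Now (\ref{eq:sample}) for $k+1$ reads
\[
x_{k+1}=F(\Lambda t_kx_k/t_{k+1})+O(\eta/t_k).
\]
Since $t_{k+1}=\Lambda t_k+O(\eta)$, and $x_k$ is bounded by (\ref{eq:range}), the lemma follows.
\end{proof}

\subsection{Dynamics of the output}

In the exact case, $(x_k)_{k\ge2}$ is an orbit of $F$. At time $t_k$ we have $c^k=0$, so (\ref{eq:a}) gives $t_k\psi(x_k)\ge a\ge0$. This contradicts Lemma~\ref{lem:F} and proves part (i).

In the noisy case put $x_0=x^*$, so that $x_1=F(x_0)$. We have $t_k\ge Q^{6(k-1)}T$. So the errors in Lemma~\ref{lem:reg} are $O(C_0T^{-1/3}Q^{-2k})$, and Lemma~\ref{lem:F} applies when $T$ is large. It gives, again for large $T$,
\[
\psi(x_k)\ge\delta Q^{-k}\ge\delta Q^{-1}(T/t_k)^{1/6}\ge t_k^{-1/6}.
\]
Given $t\ge T$ and $j\in\{0,1\}$, choose $k\equiv j$ such that $t$ lies between $t_k$ and an adjacent clock time. By (\ref{eq:c}), $|c^j|\ge|t-t_k|-O(\eta)$. The choice of $D'$ then gives
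\[
\hat\psi(r^j,t)+D'|c^j|\ge t_k^{5/6}+|t-t_k|-O(\eta)\ge t^{5/6}-O(\eta).
\]
The first term in (\ref{eq:a}) is $(\Lambda-2)t+O(\eta)$. Hence $a\ge t^{3/4}$ for large $T$. This completes the proof of Theorem~\ref{thm:network}.\qed

\section{Modification of the network and stability}\label{sec:switch}

We now embed the network in an autonomous system with state $\xi=(\alpha,\beta,p,q)\in\R^m\times\R^m\times\R\times\R$. Each coordinate is the input of a relay. We denote the relay speeds by $u=(u^\alpha,u^\beta,u^p,u^q)$, so that $u_i\in\Sgn(\xi_i)$. Put
\[
K=\max_i\|L_i\|+3,\qquad C_1=11mK,\qquad \epsilon=\frac1{36C_1},\qquad h=\frac{\epsilon\,a(u^\alpha,1)}{\|a\|},
\]
and note that $|h|\le\epsilon$. The system is
\begin{equation}\label{eq:system}
\begin{aligned}
\dot\alpha_i&=L_i(u^\alpha,1)+K(u^\beta_i-u^q),\\
\dot\beta_i&=-L_i(u^\alpha,1)-u_i^\alpha-K(u^\beta_i-2u^q),\\
\dot p&=h+(u^p-1)+(2+2\epsilon)(1-u^q),\\
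\dot q&=1+u^p-u^q .
\end{aligned}
\end{equation}
A solution is a Lipschitz path satisfying (\ref{eq:system}) almost everywhere, for some measurable $u$ with $u_i\in\Sgn(\xi_i)$.

The pair $(p,q)$ is the switch. We call a state \emph{running} if $p\ge0$ and $q>0$. While $q>0$ we have $u^q=1$, and hence $\dot\beta_i\ge2$. Once $\beta>0$ as well, $\alpha$ evolves as the vector of inputs of the original network. While $q=0$, the speed $u^q$ turns out to be small, and $\beta$ cancels the couplings $L_i$.

\begin{lemma}\label{lem:switch}
Let $\rho\in[0,1]$.
\begin{enumerate}
\item[(i)] Every solution either reaches the origin, or is running at all large times and has $q\to\infty$.
\item[(ii)] A solution with $\xi(0)=0$ and $\xi\ne0$ on $(0,\delta]$ is running on some interval $(0,\delta']$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $q<0$ then $\dot q\ge1$. So $q$ becomes nonnegative in finite time and remains so; we consider only such times. A Lipschitz function has zero derivative almost everywhere on its zero set. The times with $q=0$ and $p>0$ therefore form a null set, since $\dot q\ge1$ there. At almost every other time, (\ref{eq:system}) gives one of the following rows.
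\[
\begin{array}{l|ccc}
 & u^q & \dot p & \dot q\\ \hline
q>0,\ p>0 & 1 & h & 1\\
q>0,\ p=0 & 1 & 0 & 1-h\\
q>0,\ p<0 & 1 & h-2 & -1\\
q=0,\ p<0 & 0 & h+2\epsilon & 0\\
q=0,\ p=0 & (h+2\epsilon)/(1+2\epsilon) & 0 & 0
\end{array}
\]
Define
\[
V=\sum_i\big(|\alpha_i|+2|\beta_i|\big),\qquad G=3C_1(q+p^-).
\]
We claim that $\dot V-\dot G\le-1/4$ almost everywhere on $\{V>0\}$.

Where $q>0$, the table gives $\dot G\ge3C_1/2$. Also $\dot V\le C_1$, because $|\dot\alpha_i|\le3K$ and $|\dot\beta_i|\le4K$. This proves the claim there.

Where $q=0$, the table gives $\dot G\ge-9C_1\epsilon=-1/4$ and $|u^q|\le3\epsilon\le1/(2K)$. If $\beta_i\ne0$, then
\[
\tfrac d{dt}|\beta_i|\le(K-2)-K+1=-1 .
\]
So $\frac d{dt}|\beta_i|=-|\dot\beta_i|$ almost everywhere, with $|\dot\beta_i|\ge1$ where $\beta_i\neq0$. Next, $\dot\alpha_i=-\dot\beta_i-u_i^\alpha+Ku^q$, so $\frac d{dt}|\alpha_i|\le|\dot\beta_i|-1/2$ where $\alpha_i\ne0$. Summing over $i$ gives $\dot V\le-1/2$ where $V>0$. The claim follows.

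As $G\ge0$, the inequality $V\le G$ is reached in finite time and is then preserved. From then on, $p=q=0$ implies $\xi=0$.

The table shows two more facts. First, once $p<0$, the coordinate $q$ falls to zero, and then $p$ rises to zero. So $p$ stays negative until $(p,q)=(0,0)$, and this happens in finite time. Second, on an interval where $p\ge0$ and $(p,q)\ne(0,0)$ we have $\dot q\ge1/2$. Together these prove (i).

In (ii), $q\ge0$ and $V\le G$ hold from time $0$, so $(p,q)\ne(0,0)$ on $(0,\delta]$. By the first fact, the times in $(0,\delta]$ with $p<0$ form an interval $(s,\delta]$, possibly empty. If $s=0$, then $q$ stays at zero and $p$ increases from zero, which is absurd. So $p\ge0$ on some $(0,\delta']$, and the second fact gives $q>0$ there.
\end{proof}

\begin{prop}\label{prop:stable}
If $\rho=4^{-n}$ and $n\in\HH$, every solution of (\ref{eq:system}) reaches the origin and stays there.
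\end{prop}

\begin{proof}
Suppose that a solution is running and has $\beta>0$ on an interval $(s,s+\tau)$. For $t<\tau$ put $v(t)=\int_s^{s+t}u^\alpha$. Since $u^q=u_i^\beta=1$ and $u^p\le1$,
\begin{equation}\label{eq:offset}
\dot v_i\in\Sgn\big(\alpha_i(s)+L_i(v,t)\big),\qquad
0\le p(s+t)\le p(s)+\epsilon\,a(v,t)/\|a\| .
\end{equation}

If the solution never reaches the origin, then by Lemma~\ref{lem:switch}(i) and $\dot\beta_i\ge2$, we have (\ref{eq:offset}) for some $s$ with $\tau=\infty$. In this case let $\lambda\to\infty$. If the solution leaves the origin, let $s$ be the start of an excursion. By Lemma~\ref{lem:switch}(ii) and $\dot\beta_i\ge2$, we have (\ref{eq:offset}) with $\alpha(s)=0$, $p(s)=0$ and some $\tau>0$. In this case let $\lambda\to0$.

In both cases the $1$-Lipschitz paths $v(\lambda t)/\lambda$ converge along a subsequence, locally uniformly on $[0,\infty)$. The limit starts at zero and has $a\ge0$. Its $i$-th coordinate has slope $\pm1$ wherever $\pm L_i>0$, so it is an exact solution of the network. This contradicts Theorem~\ref{thm:network}(i).
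\end{proof}

\section{The Skorokhod problem and proof of the main result}\label{sec:wrapup}

Write (\ref{eq:system}) as $\dot\xi=b+Mu$. The matrix $M$ is rational and does not depend on $\rho$, while $b=b^0+\rho b^1$ with $b^0,b^1$ rational. Fix a rational $\gamma>0$ such that $\gamma(|b_i|+\sum_j|M_{ij}|)\le1/4$ for all $i$ and all $\rho\in[0,1]$. In dimension $d=2(2m+2)$, define
\begin{equation}\label{eq:R}
R=\begin{pmatrix}I&I\\ I+2\gamma M&I\end{pmatrix},\qquad
\theta=\begin{pmatrix}-\one\\ -\one+\gamma(b-M\one)\end{pmatrix}=\theta^0+\rho\theta^1 .
\end{equation}
Pairs of coordinates coupled through a block of ones also appear in~\cite{GK10}. The diagonal entries of $R$ equal $1$, and the negative entries in each row sum to at least $-1/2$. So $\tilde R\one>0$ for every principal submatrix $\tilde R$, and $R$ is completely-$\mathcal S$.

Consider a solution of (\ref{eq:SP}) started at a time $T$ instead of $0$. Split $z=(z',z'')$, and likewise $y$ and $w$, according to the blocks of $R$. Put
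\[
\xi=(z''-z')/\gamma,\qquad U=2y'-(t-T)\one,\qquad \mu_i=\min(z_i',z_i'').
\]
Subtracting the two block rows gives
\begin{equation}\label{eq:xi}
\xi(t)=\xi(T)+b(t-T)+MU(t)+(w''(t)-w'(t))/\gamma .
\end{equation}

\begin{lemma}\label{lem:embed}
Suppose that $|\Delta w|\le\zeta(t)$ on every $[s,t]\subset[T,\infty)$, where $\zeta$ is nondecreasing. Then
\[
\mu_i(t)\le\big(\mu_i(T)-\tfrac34(t-T)\big)^++4\zeta(t).
\]
Moreover, $U_i$ is a $(2\mu_i(T)+10\zeta)$-response to $\xi_i$, and the conclusion of (\ref{eq:R2}) holds as soon as $\pm\xi_i>0$ on $(s,t)$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta(t)$. We have
\begin{equation}\label{eq:zprime}
\Delta z_i'=-\Delta t+\Delta w_i'+\Delta y_i'+\Delta y_i''.
\end{equation}
Apply this between $s$ and the last zero of $z_i'$ in $[s,t]$, after which $y_i'$ is constant. (If there is no zero, $\Delta y_i'=0$.) We get $0\le\Delta y'_i\le\Delta t+\zeta$, and so $|\Delta U_i|\le\Delta t+2\zeta$. By (\ref{eq:xi}), it follows that $\gamma|\Delta\xi_i|\le\Delta t/4+3\zeta$.

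If $\mu_i>0$ on $(s,t)$, then $y_i'$ and $y_i''$ are constant there. So both $\Delta z_i'$ and $\Delta z_i''$ are at most $-\frac34\Delta t+4\zeta$. Taking for $s$ the last zero of $\mu_i$, or $T$ if there is none, gives the bound on $\mu_i$.

If $\xi_i<0$ on $(s,t)$, then $z_i'>0$, so $\Delta U_i=-\Delta t$. If $\xi_i>0$ on $(s,t)$, then $y_i''$ is constant and $z_i'=\mu_i$. By (\ref{eq:zprime}),
\[
|\Delta U_i-\Delta t|=2|\Delta\mu_i-\Delta w_i'|\le2\mu_i(T)+10\zeta.\qedhere
\]
\end{proof}

For a fluid path, Lemma~\ref{lem:embed} shows that $\mu=0$ after a finite time. Applying it again from that time, we find that
\begin{equation}\label{eq:fluid}
\text{from some time on, $z=\gamma(\xi^-,\xi^+)$ and $\xi$ solves (\ref{eq:system}).}
\end{equation}

\begin{prop}\label{prop:escape}
Let $\rho=4^{-n}$ with $n\notin\HH$. For every sufficiently large $T$ there is $z^T\in\R^d_+$ with the following property. Every solution of the Skorokhod problem on $[T,\infty)$ with $|z(T)-z^T|\le1$ and $|w(t)|\le t^{2/3}$ for all $t\ge T$ has $q(t)=t+O(t^{2/3})$. In particular, $|z(t)|\to\infty$.
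\end{prop}

\begin{proof}
Let $z^T=\gamma(\xi^-,\xi^+)$ for the state $\xi$ given by
\[
\alpha_i=L_i(Tv^*,T),\qquad \beta_i=q=T,\qquad p=\epsilon\,a(Tv^*,T)/\|a\|.
\]
Then $\mu_i(T)\le1$, and Lemma~\ref{lem:embed} applies with $\zeta(t)=2t^{2/3}$. All implied constants below are independent of $T$.

Put $v=Tv^*+U^\alpha$. Suppose that one of $\beta_1,\ldots,\beta_m,p,q$ is ever nonpositive, and let $T'$ be the first such time. On $[T,T']$ each of $U_i^\beta$, $U^p$ and $U^q$ equals $t-T+O(t^{2/3})$. Substituting in (\ref{eq:xi}) and using the form of (\ref{eq:system}), we get
\begin{align*}
\alpha_i&=L_i(v,t)+O(t^{2/3}), & \beta_i&\ge t-O(t^{2/3}),\\
p&=\epsilon\,a(v,t)/\|a\|+O(t^{2/3}), & q&=t+O(t^{2/3}).
\end{align*}
By the first relation and Lemma~\ref{lem:embed}, $v$ is an $\eta$-solution of the network on $[T,T']$ with $\eta=C_0t^{2/3}$, where $C_0$ does not depend on $T$. Theorem~\ref{thm:network}(ii) gives $a\ge t^{3/4}$. So for large $T$ all of $\beta_i,p,q$ are positive at $T'$, a contradiction. Hence they are always positive, and the estimate for $q$ holds at all times.
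\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R,\theta^0,\theta^1$ from (\ref{eq:R}). If $n\in\HH$, every fluid path reaches the origin and stays there, by (\ref{eq:fluid}) and Proposition~\ref{prop:stable}. Theorem~\ref{thm:DW} then gives positive recurrence.

Let $n\notin\HH$. Proposition~\ref{prop:escape} with $w=0$ gives a fluid path with $q(t)/t\to1$. A limit of its rescalings is a fluid path from the origin with $q(t)=t$. Now take any fluid path from $z_0$. By (\ref{eq:fluid}) and Lemma~\ref{lem:switch}(i), it either tends to infinity or reaches the origin. In the second case we continue it by the path just found. This proves the statement about fluid paths.

Let $W$ be the driving Brownian motion, and let $\mathcal E$ be the event $|Z(t)|\to\infty$. For large $T$, with probability at least $1/2$ we have $|W(s)|\le(T+s)^{2/3}$ for all $s\ge0$. Fix such a $T$ for which Proposition~\ref{prop:escape} also holds. Then $\mathbb P_z(\mathcal E)\ge1/2$ whenever $|z-z^T|\le1$.

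Now start from any $z$. Consider the event that, for $t\in[0,1]$, the path $z+\theta t+W(t)$ stays within $\delta$ of $(1-t)z+tz^T\in\R^d_+$. Since $\Sigma$ is nonsingular, the Cameron--Martin formula bounds its probability away from zero, uniformly for $z$ in bounded sets. On this event, evaluating (\ref{eq:SP}) at the last zero of $Z_i$ in $[0,1]$, if there is one, gives
\[
y_i(1)\le\delta+\tfrac12|y(1)| .
\]
So $|y(1)|\le2\delta$, and $|Z(1)-z^T|\le1$ if $\delta$ is small. By the Markov property, $\mathbb P_z(\mathcal E)$ is bounded away from zero on bounded sets.

By L\'evy's zero--one law, $\mathbb P_{Z(t)}(\mathcal E)$ converges almost surely to the indicator of $\mathcal E$ as $t\to\infty$ through the rationals. Outside $\mathcal E$, the process visits some bounded set at arbitrarily large rational times, so the limit cannot be zero. Hence $\mathcal E$ has probability one.
\end{proof}

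It remains to prove the upper bound in Corollary~\ref{cor:main}.

\begin{prop}\label{prop:re}
There is an algorithm which, given rational $\theta$ and a rational completely-$\mathcal S$ matrix $R$, halts if and only if $(\theta,R)$ is globally stable.
\end{prop}

\begin{proof}
At almost every time of a fluid path, $\dot y$ lies in the polyhedron
\[
\{u\ge0:\ u_i=0\text{ for }i\notin S,\ \ (\theta+Ru)_i=0\text{ for }i\in S\},
\]
where $S$ is the set of zero coordinates of $z$. This polyhedron is bounded, since a recession direction would contradict the oscillation inequality for the principal submatrix $R_{SS}$. So linear programming yields a rational $C$ with $|\dot y|,|\dot z|\le C$ for all fluid paths.

For $k=1,2,\ldots$ divide $[0,k]$ into intervals of length $1/k$. Ask whether there are $z_0$ with $|z_0|=1$ and a path $y$ from zero, linear on each interval with slopes in $[0,C]$, such that $z=z_0+\theta t+Ry$ has the following properties:
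\begin{itemize}
\item $z\ge0$ and $|z|\ge1/2$ at all grid points;
\item $y_i$ is constant on each interval at whose left end $z_i>C/k$.
\end{itemize}
This is a Boolean combination of rational linear inequalities, so it can be decided. The algorithm halts at the first negative answer.

If it never halts, the Arzel\`a--Ascoli theorem produces a fluid path with $|z|\ge1/2$ forever. Suppose that it halts at $k$. Interpolating at the grid points shows that no fluid path with $|z_0|=1$ keeps $|z|\ge1/2$ on $[0,k]$. By scaling and iteration, from any time $s$ a fluid path reaches zero within time $2k|z(s)|$. It cannot leave zero again, as we see by letting $s$ decrease to the start of an excursion. So $(\theta,R)$ is globally stable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} to a many-one complete recursively enumerable set $\HH$, and let $d_0$ be the resulting dimension. For $d>d_0$, append an identity block to $R$ and coordinates $-1$ to $\theta$. The new coordinates of a fluid path go to zero independently of the old ones. The first $d_0$ coordinates of the new SRBM form an SRBM with the old drift and reflection matrix. So both conclusions of the theorem persist, and $n\mapsto\theta^0+4^{-n}\theta^1$ reduces $\HH$ to each of (a), (b) and (c). Problem (b) is recursively enumerable by Proposition~\ref{prop:re}.
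\end{proof}

\end{document}
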